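\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\MR}{M_\R}
\newcommand{\up}[1]{\langle #1\rangle}

\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\wt}{wt}

\title[The optimal lattice pyramid bound]
{The optimal lattice pyramid bound for polytopes of given degree}
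\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nill proved that an $n$-dimensional lattice polytope of degree $d$ with at most $n+1+c$ vertices is a lattice pyramid if $n\geq c(2d+1)+4d-1$.
We determine the optimal bound for all $c$ and $d$. It is at most $c+4d-1$.
We also find the optimal bound in terms of $d$ and the linear coefficient of the $h^*$-polynomial, and a nearly optimal one in terms of $d$ and the leading coefficient.
With no assumption on vertices or coefficients, we show that $n>2d$ forces lattice width one, as conjectured by Dickenstein and Nill, and that there is always a Cayley decomposition of length at least $n+3-4d$. Here the factor $4$ is best possible.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $P\subseteq\R^n$ be a lattice polytope of dimension $n\geq1$, so its vertex set $\V(P)$ lies in $\Z^n$. The \emph{$h^*$-polynomial} $h^*_P(t)=\sum_i h^*_it^i$ is defined by
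\[\sum_{k\geq0}|kP\cap\Z^n|\,t^k=\frac{h^*_P(t)}{(1-t)^{n+1}}.\]
Its coefficients are non-negative integers that add up to the normalized volume of $P$, and $h^*_1=|P\cap\Z^n|-n-1$. Its degree $d$ is called the \emph{degree} of $P$. By Ehrhart reciprocity, $(n+1-d)P$ is the first multiple of $P$ with interior lattice points, and it has exactly $h^*_d$ of them. See \cite{BR07,BN07} for these facts.

\begin{definition}
$P$ is a \emph{lattice pyramid} if an affine lattice automorphism maps it to $\conv(0,B\times\{1\})$ for some lattice polytope $B\subseteq\R^{n-1}$.
\end{definition}

A lattice pyramid has the same $h^*$-polynomial as its base, and every polytope of degree $0$ is a lattice pyramid. Batyrev \cite{Bat07} showed that $P$ is a lattice pyramid once $n$ is large in terms of the degree and the volume. Nill \cite[Theorem 1.7]{Nil08} replaced the volume by a combinatorial invariant:

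\begin{thm}[Nill]\label{nill}
An $n$-dimensional lattice polytope with at most $n+1+c$ vertices and degree at most $d$ is a lattice pyramid if
\[n\geq c(2d+1)+4d-1.\]
\end{thm}

The optimal bound is known in two cases. For $d=1$ it follows from the classification in \cite{BN07}. For $c=0$ Higashitani \cite{Hig16} showed that it equals $f(2d)$, where
\[f(w):=\sum_{j\geq0}\Bigl\lfloor\frac{w}{2^j}\Bigr\rfloor=2w-\beta(w)\]
and $\beta(w)$ is the number of ones in the binary expansion of $w$. In general, a bound of the form $c+O(d^2)$ can be extracted from the Cayley theorem of Haase, Nill and Payne \cite{HNP09} recalled below. Nill and Padrol \cite{NP15} proved that $n\geq c+2d$ makes $P$ a pyramid in the combinatorial sense, where the apex may have any lattice distance from the base.

\medskip

Our main result gives the optimal bound in all cases:

\begin{thm}\label{main}
For integers $c\geq0$ and $d\geq1$ let
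\begin{align*}
n(c,d)&:=\max\{f(2d),\;c+2+f(2d-2)\}\\
&\phantom{:}=\max\{4d-\beta(d),\;c+4d-2-\beta(d-1)\}.
\end{align*}
An $n$-dimensional lattice polytope with at most $n+1+c$ vertices and degree at most $d$ is a lattice pyramid if
\[n\geq n(c,d).\]
For every $c$ and $d$ this fails in dimension $n(c,d)-1$.
\end{thm}

In particular $n\geq c+4d-1$ always suffices. For $d=2$ the bound $5c+7$ of Theorem~\ref{nill} becomes $\max\{7,c+5\}$.

Since $P$ has at most $n+1+h^*_1$ vertices, the theorem applies with $c=h^*_1$. The optimal bound in terms of $h^*_1$ is slightly different:

\begin{thm}\label{linear}
Let $P$ be an $n$-dimensional lattice polytope of degree $d\geq1$ with $h^*_1=c$. Then $P$ is a lattice pyramid if
\[n\geq\begin{cases}
f(2d)&\text{for }c=0,\\
c+4&\text{for }c\geq1\text{ and }d=2,\\
c+2+f(2d-2)&\text{for }c\geq1\text{ and }d\neq2.
\end{cases}\]
This is optimal for every pair $(c,d)$ that occurs, that is, for all $(c,d)\neq(0,1)$.
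\end{thm}

Nill conjectured that any coefficient $h^*_i$ with $1\leq i\leq d$ can take the place of $h^*_1$ \cite[Conjecture 1.8]{Nil08}. For $1<i<d$ this is false, see Remark~\ref{middle}. For $i=d$ it follows from the volume bound in \cite{HNP09}, which is doubly exponential in $d^2$. We show that a linear bound holds:

\begin{thm}\label{leading}
An $n$-dimensional lattice polytope of degree $d\geq1$ is a lattice pyramid if
\[n\geq h^*_d+4d-2.\]
\end{thm}

For $d=1$ this is optimal. For larger $d$ we do not know the exact bound, but for every value of $h^*_d$ ours is within $O(\log d)$ of it (Example~\ref{near}). For Gorenstein polytopes, which have $h^*_d=1$, the sharp bound is $n\geq3d$ \cite{Nil24}; see also \cite{KN26}.

A polytope of normalized volume $V$ and degree $d\geq1$ has $h^*_d\leq V-1$. So the product $(V-1)(2d+1)$ in \cite[Proposition 1.5]{Nil08} can be replaced by a sum:

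\begin{cor}
An $n$-dimensional lattice polytope of degree $d\geq1$ and normalized volume $V$ is a lattice pyramid if $n\geq V+4d-3$.
\end{cor}

\medskip

If only the degree is fixed, there are non-pyramids in arbitrarily high dimension. The right substitute for a pyramid is then the following.

\begin{definition}
$P$ has a \emph{Cayley decomposition of length $m$} if a surjective affine lattice map $\Z^n\to\Z^{m-1}$ sends it onto the standard simplex $\Delta_{m-1}$. Equivalently, $P$ is isomorphic to
\[P_1*\cdots*P_m:=\conv(P_1\times\{e_1\},\ldots,P_m\times\{e_m\})\]
for lattice polytopes $P_i\subseteq\R^{n+1-m}$. We call $P$ \emph{spanning} if $P\cap\Z^n$ affinely generates $\Z^n$.
\end{definition}

A decomposition of length at least two exists if and only if $P$ has lattice width one. If one of the $P_i$ is a point, then $P$ is a lattice pyramid.

Haase, Nill and Payne \cite{HNP09} found a decomposition of length at least $n+1-(d^2+19d-4)/2$. Dickenstein and Nill \cite[Conjecture 1.2]{DN10} conjectured that for $n>2d$ there is one of length at least $n+1-2d$. This is known for smooth polytopes \cite{DDP09,DN10} and for Gorenstein polytopes \cite{HNP09}; see \cite{DHNP13} for a version with the $\mathbb{Q}$-codegree. Higashitani \cite{Hig16} disproved the conjectured length in general, and left open whether $n>2d$ implies lattice width one.

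\begin{thm}\label{cayley}
Let $P$ be an $n$-dimensional lattice polytope of degree $d\geq1$.
\begin{enumerate}
\item If $n>2d$, then $P$ has lattice width one.
\item If $P$ is spanning, then it has a Cayley decomposition of length at least $n+1-2d$.
\item In any case, $P$ has a Cayley decomposition of length at least $n+3-4d$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are sharp, since $2\Delta_{2d}$ is spanning and has degree $d$ and width two. In (3) the factor $4$ cannot be lowered (Example~\ref{bch}); we do not determine the lower order term.

\bigskip

Section~2 bounds the number of apexes of $P$ that have lattice distance greater than one from their base. In Section~3 we deduce Theorems~\ref{main} and~\ref{linear}, and in Section~4 Theorem~\ref{leading}. Section~5 contains the proof of Theorem~\ref{cayley} and does not use these results.

\section{Apexes of lattice polytopes with fixed degree}

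From now on we put $N:=n+1$ and work in a lattice $M$ of rank $N$. The polytope $P$ lies in the hyperplane of $\MR=M\otimes\R$ on which a primitive linear form $\height\colon M\to\Z$ equals $1$. Let $C$ be the cone over $P$, and let $d$ be the degree of $P$. Then
\begin{equation}\label{codeg}
\height(z)\geq N-d\quad\text{for all }z\in M\cap\inter C,
\end{equation}
and equality holds for exactly $h^*_d$ points. A linear form is \emph{integral} if it maps $M$ to $\Z$. For $\gamma\in\R$ we write $\{\gamma\}\in[0,1)$ and $\up{\gamma}\in(0,1]$ for the numbers congruent to $\gamma$ modulo $\Z$.

Fix a set $A$ with $\V(P)\subseteq A\subseteq P\cap M$, and write $|A|=N+c$. We call $a\in A$ an \emph{apex} if $a\notin\lin(A\setminus\{a\})$. In this case let $u_a$ be the linear form that is $1$ on $a$ and $0$ on $A\setminus\{a\}$. Then $P$ is a lattice pyramid if and only if $u_a$ is integral for some apex $a$.

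Let $U$ be the set of apexes, $T:=A\setminus U$ and $r:=\dim\lin T$. Then
\[N=r+|U|\qquad\text{and}\qquad|T|=r+c.\]
We consider the group
\[\Gamma:=\{(u_a(v)+\Z)_{a\in U}\,:\,v\in M\}\subseteq(\R/\Z)^U.\]
The \emph{support} of an element is the set of its non-zero coordinates. The union of all supports consists of the apexes $a$ for which $u_a$ is not integral.

The next lemma is the greedy argument of \cite[Section 2]{Nil08}, in the form given to it in \cite[Section 2]{Hig16}. We include the short proof.

\begin{lemma}\label{greedy}
If all elements of a subgroup of $(\R/\Z)^U$ have supports of size at most $w$, then the union of their supports has size at most $f(w)$.
\end{lemma}

\begin{proof}
We use induction on $w$, the case $w=0$ being clear. Let $x$ be an element whose support $I$ has maximal size, and let $y$ be any element. Each index in $I$ lies in the support of $y$ or of $x+y$, and each index in $\supp(y)\setminus I$ lies in both. Hence
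\[|I|+2\,|\supp(y)\setminus I|\leq|\supp(y)|+|\supp(x+y)|\leq2|I|.\]
So the induction hypothesis applies, with $\lfloor w/2\rfloor$, to the projection of the group to $(\R/\Z)^{U\setminus I}$. This gives the bound $w+f(\lfloor w/2\rfloor)=f(w)$.
\end{proof}

We call a linearly independent set $S\subseteq A$ \emph{interior} if $\sum_{a\in S}a\in\inter C$. Equivalently, one, and hence every, combination of $S$ with positive coefficients lies in $\inter C$. The proof in \cite{Nil08} adds the vertices of $P$ one by one and loses $2d+1$ in each step. The following estimate treats all of them at once.

\begin{prop}\label{apex}
Let $S\subseteq A$ be interior, and let
\[k:=\max\{r-c,\;N-|S|\}.\]
Then every element of $\Gamma$ has a support of size at most $2d-k$. In particular, $k\leq2d$, and $u_a$ is integral for all but at most $f(2d-k)$ apexes $a$.
\end{prop}

\begin{proof}
Let $v\in M$, and let $s$ be the number of $a\in U$ with $u_a(v)\notin\Z$. In every representation $v=\sum_{a\in A}\lambda_aa$ we have $\lambda_a=u_a(v)$ for $a\in U$. Note that $\up{\gamma}+\up{-\gamma}$ equals $2$ for $\gamma\in\Z$ and $1$ otherwise, while $\{\gamma\}+\{-\gamma\}\leq1$.

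Every element of $T$ occurs in a linear relation of $A$. By adding a generic relation we find a representation with $\lambda_a\notin\Z$ for all $a\in T$. The two points
\[z_\pm:=\sum_{a\in A}\up{\pm\lambda_a}\,a\]
lie in $M\cap\inter C$. Hence \eqref{codeg} yields
\[2(N-d)\leq\height(z_+)+\height(z_-)=|T|+2|U|-s=2N-(r-c)-s.\]
Thus $s\leq2d-(r-c)$.

Next, $U\subseteq S$, because each $u_a$ is positive on $\inter C$. Extend $S$ to a basis $S\sqcup E\subseteq A$ of $\MR$, and let $\lambda_a$ now denote the coordinates of $v$ in this basis. The two points
\[z_\pm:=\sum_{a\in S}\up{\pm\lambda_a}\,a+\sum_{a\in E}\{\pm\lambda_a\}\,a\]
lie in $M\cap\inter C$, since $S$ is interior. This time we get
\[2(N-d)\leq2|S|-s+|E|=2N-(N-|S|)-s,\]
so $s\leq2d-(N-|S|)$. The last statement follows from the case $v=0$ and Lemma~\ref{greedy}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{linear}}

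We keep the notation of Section~2. The upper bounds in both theorems come from the following statement.

\begin{prop}\label{upper}
Suppose that $P$ is not a lattice pyramid.
\begin{enumerate}
\item If $c=0$, then $N\leq f(2d)$.
\item If $c\geq1$, then $N\leq c+2+f(2d-2)$.
\item If $c\geq1$, $d=2$ and $A=P\cap M$, then $N\leq c+4$.
\end{enumerate}
\end{prop}

\begin{proof}
By assumption none of the forms $u_a$ is integral.

(1) Here $U=A$ and $r=0$. Apply Proposition~\ref{apex} with $S=A$ and $k=0$.

(2) Choose a triangulation of $P$ whose vertex set is $A$. As $|A|>N$, it has two maximal simplices with a common facet. The vertex set $S$ of this facet is interior, and $|S|=N-1$. So Proposition~\ref{apex} applies with $k=\max\{r-c,1\}$, and
\[N=r+|U|\leq c+k+f(2d-k).\]
Since $f$ is strictly increasing and integer valued, $k+f(2d-k)$ is largest for $k=1$. Finally, $f(2d-1)=f(2d-2)+1$.

(3) Let $S$ and $k$ be as in (2). Now $\conv(S)\cap M=S$. We claim that $M\cap\lin S=\Z S$. Otherwise there is a non-zero lattice point $y=\sum_{a\in S}\lambda_aa$ with all $\lambda_a\in[0,1)$. It does not belong to $S$, so $\height(y)\geq2$. But then $\sum_{a\in S}a-y$ is a lattice point in $\inter C$ of height at most $N-3$, contrary to \eqref{codeg}.

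Hence $M/\Z S\cong\Z$. The forms $u_a$ take integer values on $S$, so $\Gamma$ is a quotient of $M/\Z S$ and therefore cyclic. A generator has support $U$. Proposition~\ref{apex} gives $|U|\leq4-k$, and so $N=r+|U|\leq c+4$.
\end{proof}

For the lower bounds we use three standard constructions.

\medskip

\emph{Prisms.} For $c\geq1$ let $L_c:=\Delta_c\times[0,1]$. It has $N=c+2$, it has $N+c$ vertices and no apex, and its $h^*$-polynomial is $1+ct$.

\emph{Free joins.} The free join $P\circ P'$ is the polytope of height one in the cone $C\times C'$, with respect to $M\oplus M'$ and the sum of the two heights. The $h^*$-polynomials multiply \cite{HT09}, while the ranks $N$ and the numbers of vertices add. The apexes and their forms are those of the two factors. So a free join of non-pyramids is not a lattice pyramid.

\emph{Simplices from codes} (see \cite{BH13,Hig16}). Let $\calC\subseteq\F_2^N$ be a linear code in which all words have even weight. We regard the words as $0/1$-vectors. Let $\Sigma(\calC)$ be the simplex $\conv(e_1,\ldots,e_N)$ with respect to the lattice $\Z^N+\frac12\calC$. Counting lattice points in the half-open unit cube gives
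\[h^*_{\Sigma(\calC)}(t)=\sum_{x\in\calC}t^{\wt(x)/2}.\]
The simplex is a lattice pyramid if and only if some coordinate vanishes on all of $\calC$.

\begin{example}\label{code}
Let $d\geq1$. Write $2d=\sum_{j\in J}2^j$ in binary, and let $\kappa(d):=1+\max J=\lfloor\log_2d\rfloor+2$. To $\xi\in\F_2^{\kappa(d)}$ we assign a word with one block for each $j\in J$. This block lists the values of the $2^{j+1}-1$ non-zero linear forms in $\xi_1,\ldots,\xi_{j+1}$. Its weight is $2^j$, unless $\xi_1=\cdots=\xi_{j+1}=0$.

These words form a code $\calC_d$ of length $4d-\beta(d)=f(2d)$. All weights are even, and the maximal weight $2d$ is attained whenever $\xi_1=1$. If $d\geq2$, the largest block shows that every non-zero word has weight at least $4$. Thus $\Sigma_d:=\Sigma(\calC_d)$ has $f(2d)$ vertices and degree $d$, is not a lattice pyramid, and has $h^*_1=0$ for $d\geq2$.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
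The function $n(c,d)$ is non-decreasing in both arguments. So Proposition~\ref{upper} with $A=\V(P)$ shows that a non-pyramid as in the theorem satisfies $n+1\leq n(c,d)$.

If $n(c,d)=f(2d)$, then $\Sigma_d$ attains equality. Otherwise $c\geq1$, and we take $L_c\circ\Sigma_{d-1}$, which for $d=1$ is to be read as $L_c$. This is a non-pyramid of degree $d$ with $N=c+2+f(2d-2)$ and with $N+c$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
The bounds are Proposition~\ref{upper} with $A=P\cap M$. For $c=0$ and $d\geq2$ the simplex $\Sigma_d$ shows optimality. For $c\geq1$ and $d\neq2$ so does $L_c\circ\Sigma_{d-1}$, which has $h^*_1=c$.

For $c\geq1$ and $d=2$ let $P:=P_1*\cdots*P_{c+2}$, where
\[P_1=\cdots=P_{c+1}=\conv((0,0),(1,0)),\qquad P_{c+2}=\conv((0,0),(1,2)).\]
Then $N=c+4$, and the lattice points of $P$ are its $2c+4$ vertices, so $h^*_1=c$. A lattice point in $\inter C$ has $c+2$ positive integer coordinates with respect to $e_1,\ldots,e_{c+2}$, so its height is at least $c+2$. This height occurs, because $(1,1)$ is an interior point of $P_1+\cdots+P_{c+2}$. Hence $d=2$. The only apexes are the two vertices of $P_{c+2}$. Their forms take the values $\pm\frac12$ on the lattice vector $(0,1,0,\ldots,0)$, so $P$ is not a lattice pyramid.
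\end{proof}

\begin{remark}\label{middle}
Let $d\geq3$, and let $\calC$ be spanned by the all-ones word of length $2d-2$. The non-pyramids $L_b\circ\Sigma(\calC)$ have unbounded dimension as $b$ grows, and their $h^*$-polynomial is $(1+bt)(1+t^{d-1})$. The coefficients $h^*_2,\ldots,h^*_{d-1}$ do not depend on $b$. So \cite[Conjecture 1.8]{Nil08} holds precisely for $i=1$ and $i=d$. The idea of using joins to make $h^*_1$ larger than other coefficients is due to Henk and Tagami \cite{HT09}.
\end{remark}

\section{Proof of Theorem \ref{leading}}

As in \cite{HNP09}, we start from a lattice point $z\in\inter C$ of minimal height $N-d$. We first find a subpolytope that is a lattice pyramid in many ways and still has $z$ in the interior of its cone.

\begin{lemma}\label{sub}
Let $d\geq1$. There is a set $W\subseteq\V(P)$ such that $Q:=\conv(W)$ has dimension $n$, the point $z$ is in the interior of the cone over $Q$, and $u_a$ is integral for at least $N-4d+1$ apexes $a$ of $W$.
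\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, $z$ is a positive combination of a linearly independent set $S\subseteq\V(P)$. This set is interior, so \eqref{codeg} gives $\delta:=N-|S|\leq d$.

The image of $C$ in the $\delta$-dimensional space $\MR/\lin S$ is the whole space, since the interior point $z$ maps to $0$. By Steinitz's theorem, a positively spanning subset of $\R^\delta$ contains one with at most $2\delta$ elements \cite{Dav54}. So there is a set $E\subseteq\V(P)$ with $|E|\leq2\delta$ whose image spans $\MR/\lin S$ positively. Let $W:=S\cup E$. Then $z$ is in the interior of the cone over $Q$. As this cone lies in $C$, the degree of $Q$ is $d$.

We apply Section~2 to $Q$ and $W$. Here $c=|W|-N\leq\delta$, the set $S$ is interior, and $k=\max\{r-c,\delta\}\leq2d$. Hence
\[r=(r-c)+c\leq k+\delta\leq\min\{2k,3d\}.\]
By Proposition~\ref{apex}, at least $N-r-f(2d-k)$ apexes have an integral form. If $k<2d$, then
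\[r+f(2d-k)\leq2k+2(2d-k)-1=4d-1.\]
If $k=2d$, then $r+f(0)\leq3d\leq4d-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{leading}]
Suppose that $P$ is not a lattice pyramid. Let $W$ be as in Lemma~\ref{sub}, and let $J$ be the set of apexes $a$ of $W$ for which $u_a$ is integral. Write $z=\sum_{b\in W}\lambda_bb$ with all $\lambda_b>0$. For $a\in J$ the coefficient $\lambda_a=u_a(z)$ is a positive integer. It equals $1$, since $z-a\notin\inter C$ by \eqref{codeg}. Thus
\[z=z_0+\sum_{a\in J}a,\qquad z_0:=\sum_{b\in W\setminus J}\lambda_bb\in M.\]
We make two observations.

First, $u_a\geq0$ on $C$ for $a\in J$. Indeed, $z-a$ is a positive combination of $W\setminus\{a\}$, and this set spans the hyperplane $\ker u_a$. If $C$ had points on both sides of the hyperplane, then $z-a$ would lie in $\inter C$.

Second, if $y\in C$ satisfies $u_a(y)>0$ for all $a\in J$, then $z_0+y\in\inter C$. Indeed, $y-\sum_{a\in J}u_a(y)\,a$ lies in $\lin(W\setminus J)$. So for small $\varepsilon>0$ the point $z_0+\varepsilon y$ is a positive combination of all of $W$. It therefore lies in $\inter C$, and we may add $(1-\varepsilon)y$.

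Let $a\in J$. As $u_a$ is integral and $P$ is not a lattice pyramid, $u_a$ does not vanish on $\V(P)\setminus\{a\}$. So there is a vertex $p_a\neq a$ of $P$ with $u_a(p_a)>0$. By the two observations, the Minkowski sum
\[z_0+\sum_{a\in J}\{a,p_a\}\]
consists of lattice points in $\inter C$ of height $N-d$. It has at least $|J|+1$ elements: fix a lexicographic order on $M$, and switch from the smaller to the larger element in one summand after the other. Therefore
\[h^*_d\geq|J|+1\geq N-4d+2,\]
that is, $n\leq h^*_d+4d-3$.
\end{proof}

For $d=1$ the prisms $L_b$ attain equality. For large $d$ we modify Example~\ref{code} so that only one word has maximal weight.

\begin{example}\label{near}
Let $b\geq1$ and $d\geq6$. Put $\kappa:=\kappa(d-1)$ and $d':=d-1-\kappa\geq1$. We append $\kappa$ pairs of equal coordinates to the code $\calC_{d'}$. Each pair is given by one of the forms
\[\xi_1,\quad\xi_1+\xi_2,\quad\ldots,\quad\xi_1+\xi_{\kappa(d')},\]
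and each of these $\kappa(d')\leq\kappa$ forms is used at least once. The new code $\calC$ has even weights. Its maximal weight is $2d'+2\kappa=2(d-1)$, attained only for $\xi=(1,0,\ldots,0)$. Its length is $f(2d')+2\kappa\geq4(d-1)-3\kappa$. Hence $L_b\circ\Sigma(\calC)$ is a non-pyramid of degree $d$ with $h^*_d=b$ and
\[n\geq b+4d-3\log_2d-9.\]
\end{example}

\section{Proof of Theorem \ref{cayley}}

A Cayley decomposition of length $m$ is the same as a way of writing $\height$ as a sum of $m$ non-zero integral linear forms that are non-negative on $C$ \cite[Proposition 2.3]{BN08}. We first construct such forms with respect to the sublattice generated by the lattice points of $P$. The construction merges forms along circuits. It was suggested by the non-splitting flags and iterated circuits in the theory of dual defective toric varieties \cite{CC07,Est18}, but uses no result from there.

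\begin{lemma}\label{merge}
Let $A\subseteq M$ be a finite set of points of height one that spans $\MR$, and let $C$ be the cone it generates. There are rational linear forms $u_1,\ldots,u_m$ and positive integers $N_1,\ldots,N_m$ with sum $N$ such that:
\begin{enumerate}
\item[(i)] the map $(u_1,\ldots,u_m)$ sends $A$ onto the standard basis of $\R^m$;
\item[(ii)] for every $v\in\MR$ there is a point $z\in(v+\Z A)\cap\inter C$ with
\[u_i(z)\leq\frac{N_i+1}{2}\quad\text{for }i=1,\ldots,m.\]
\end{enumerate}
\end{lemma}

Note that (i) implies $u_1+\cdots+u_m=\height$.

\begin{proof}
We use induction on $|A|$. If $A$ is a basis, we take the dual basis and $N_i=1$, and we obtain $z$ by reducing the coordinates of $v$ into $(0,1]$.

Otherwise $A=A'\sqcup\{p\}$, where $A'$ still spans $\MR$. Let $u_i$ and $N_i$ be given for $A'$. The rational numbers $\mu_i:=u_i(p)$ have sum $1$. Let $K:=\{i:\mu_i\neq0\}$. We replace the forms $u_i$ and the numbers $N_i$ with $i\in K$ by the single form and number
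\[u_K:=\sum_{i\in K}u_i,\qquad N_K:=\sum_{i\in K}N_i,\]
and keep the others. Since $u_K(p)=1$ and $u_i(p)=0$ for $i\notin K$, property (i) holds for $A$.

Let $v\in\MR$. For each $\tau\in\R$, apply (ii) for $A'$ to $v-\tau p$. This gives a point $z_\tau\in(v-\tau p+\Z A')\cap\inter C$ with $u_i(z_\tau)\leq(N_i+1)/2$ for all $i$. As $u_i(z_\tau)\equiv u_i(v)-\tau\mu_i$ modulo $\Z$, we even have
\[u_i(z_\tau)\leq g_i(\tau):=\frac{N_i+1}{2}-\Bigl\{\frac{N_i+1}{2}-u_i(v)+\tau\mu_i\Bigr\}.\]
Let $D$ be a common denominator of the $\mu_i$. For $i\in K$ we have $\mu_i\neq0$, so the mean of $g_i$ over $[0,D]$ is $N_i/2$. The mean of $\{\tau\}$ is $1/2$. Hence there is a $\tau$ with
\[\{\tau\}+\sum_{i\in K}g_i(\tau)\leq\frac{N_K+1}{2}.\]
The point $z:=z_\tau+\{\tau\}p$ lies in $(v+\Z A)\cap\inter C$. It satisfies $u_K(z)\leq(N_K+1)/2$, and $u_i(z)=u_i(z_\tau)$ for $i\notin K$. This proves (ii).
\end{proof}

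\begin{proof}[Proof of Theorem \ref{cayley}]
We apply Lemma~\ref{merge} to $A=P\cap M$. Each form $u_i$ defines a character
\[\chi_i(v):=\exp\bigl(2\pi\sqrt{-1}\,u_i(v)\bigr)\]
of the finite group $G:=M/\Z A$. A sum of some of the $u_i$ is integral if and only if the product of their characters is trivial. Put $\varepsilon_i:=(-1)^{N_i+1}$, and for $v\in M$ let $e(v)$ be the number of indices $i$ with $\chi_i(v)=\varepsilon_i$. We claim that
\begin{equation}\label{many}
e(v)\geq N-2d\quad\text{for all }v\in M.
\end{equation}
Let $z_\pm\in M\cap\inter C$ be the points that (ii) provides for $\pm v$. Then $u_i(z_+)+u_i(z_-)$ is an integer and at most $N_i+1$. Equality forces $u_i(z_+)=(N_i+1)/2$, and hence $\chi_i(v)=\varepsilon_i$. Summing over $i$ and using \eqref{codeg}, we get $2(N-d)\leq N+e(v)$. This is \eqref{many}.

(1) If $n>2d$, then $e(v)\geq2$ for all $v$. So $m\geq2$, and the function
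\[\prod_{i=2}^m(1-\varepsilon_i\chi_i)\]
vanishes on $G$. As is common in zero-sum theory, we expand the product and average over $G$. The empty subset of $\{2,\ldots,m\}$ contributes $1$, and non-trivial characters have mean $0$. So $\prod_{i\in K}\chi_i$ is trivial for some non-empty $K\subseteq\{2,\ldots,m\}$. The forms $\sum_{i\in K}u_i$ and $\sum_{i\notin K}u_i$ give a Cayley decomposition of length two.

(2) If $P$ is spanning, then $G$ is trivial and all $u_i$ are integral. By \eqref{many}, $m\geq e(0)\geq N-2d$.

(3) Let $l$ be the number of integral forms among the $u_i$. If $l=m$, we are done as in (2), since $N-2d\geq N+2-4d$. So let $l<m$. The $l$ integral forms and the sum of the remaining ones give a Cayley decomposition of length $l+1$. A non-trivial character takes any given value on at most half of $G$. Averaging \eqref{many} over $G$ therefore yields
\[N-2d\leq l+\frac{m-l}{2}\leq\frac{N+l}{2},\]
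that is, $l\geq N-4d$. Equality would require $m=N$ and $e(v)=N-2d$ for all $v$. But $m=N$ means that all $N_i$ equal $1$, and then $e(0)=N$. Hence $l+1\geq N+2-4d=n+3-4d$.
\end{proof}

Higashitani's counterexamples \cite{Hig16} come from the duals of Hamming codes. Duals of BCH codes show that part (3) has the right leading term.

\begin{example}\label{bch}
Fix $s\geq1$, and let $k$ be large. Let $\calB$ be the narrow-sense binary BCH code of length $N=2^k-1$ and designed distance $2s+1$, and let $\calC:=\calB^\perp$. The code $\calB$ has minimum weight at least $2s+1$. It contains the all-ones word, so $\calC$ has even weights. By the Carlitz--Uchiyama bound \cite[Chapter 9]{MS77}, these weights are at most $2^{k-1}+(s-1)2^{k/2}$. Hence $\Sigma(\calC)$ has degree $d\leq(1+o(1))N/4$ as $k\to\infty$.

In a Cayley decomposition of $\Sigma(\calC)$ of length $m$, the forms are non-zero $0/1$-vectors with disjoint supports. They are integral on $\frac12\calC$, so they belong to $\calB$. Thus $m\leq N/(2s+1)$, and
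\[n+1-m\geq\frac{2s}{2s+1}\,N\geq\Bigl(\frac{8s}{2s+1}-o(1)\Bigr)d.\]
As $s$ is arbitrary, no bound of the form $m\geq n-\alpha d-O(1)$ holds with $\alpha<4$.
\end{example}

\begin{remark}
Lemma~\ref{merge} also shows that an $n$-dimensional lattice polytope $P$ with an interior lattice point $o$ has covering radius at most $n/2$. This is the inequality in Conjecture~A of Codenotti, Santos and Schymura \cite{CSS22}; we do not address its equality case.

Take $A=P\cap M$. Each $u_i$ attains its maximum or minimum over $P$ at $o$, so it is constant on $P$, and $m=1$. Let $v\in\MR$ have height $h\in(n/2,n/2+1]$. The point $z$ in (ii) has height in $h+\Z$ and at most $n/2+1$, hence at most $h$. Adding a non-negative integer multiple of $o$ gives a point of $hP$ in $v+M$. So the translates of $hP$ by lattice vectors of height zero cover the hyperplane of height $h$, and $h$ may be arbitrarily close to $n/2$.
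\end{remark}

\end{document}
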